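\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tef}{transcendental entire function}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Entire functions with the same Julia set]{Unrelated entire functions with the same Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two polynomials with the same Julia set are permutable up to a symmetry. We show that nothing of this kind holds for transcendental entire functions. We construct infinitely many such functions with the same Julia set, different from the plane, no two of which are algebraically dependent or satisfy a non-trivial equation $\alpha\circ f=\beta\circ g$. They generate a free semigroup, all of whose elements have this Julia set. On the other hand, only countably many entire functions can share a Julia set other than the plane, and a functional equation does hold when one of the two functions is hyperbolic.
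\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map or a {\tef}, with iterates $f^n$. The \emph{Julia set} $J(f)$ consists of the points near which these iterates fail to be normal, and its complement is the \emph{Fatou set} $F(f)$; see \cite{Ber} for the basic theory. Two functions are \emph{permutable} if $f\circ g=g\circ f$.

Fatou \cite{Fa} and Julia \cite{Ju} proved that permutable rational maps of degree at least two have the same Julia set, and Baker \cite{Ba84} asked whether this is also true for entire functions. Bergweiler and Hinkkanen \cite{BH} obtained a positive answer when there are no fast escaping wandering domains, and Benini, Rippon and Stallard \cite{BRS} extended this to allow multiply connected ones. We refer to the surveys \cite{BR,Ku} for further work on Baker's question.

Our subject is the converse problem, which is mentioned in \cite{BRS}: if $J(f)=J(g)$, how are $f$ and $g$ related? The case where the Julia set is the whole plane has to be excluded, since it occurs for uncountably many functions.

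For polynomials of degree at least two, the work of Baker and Eremenko \cite{BE} and of Beardon \cite{Bea} shows that $J(f)=J(g)$ implies $f\circ g=\sigma\circ g\circ f$, where $\sigma$ is a Euclidean symmetry of the Julia set. For rational maps, Levin and Przytycki proved the following; see also \cite{Di,DFG}.

\begin{theorem}[\cite{LP}]\label{LP}
Let $f$ and $g$ be rational maps of degree at least two, without parabolic or rotation domains. Suppose that they have the same Julia set, and that this is not the sphere, a circle or an arc of a circle. Then there are iterates $F$ of $f$ and $G$ of $g$, and $m,n\in\N$, such that
\[
(F^{-1}\circ F)\circ F^m=(G^{-1}\circ G)\circ G^n
\]
for suitable branches of the inverses.
\end{theorem}

The familiar transcendental examples point in the same direction. If $f(z)=z+\sin z$ and $g=f+2\pi$, then $J(f)=J(g)$ and the functions are permutable. If $f(z)=\sin z$ and $g=f+2\pi$, then $J(f)=J(g)$ and $f\circ g=f\circ f$. In both examples, as in the polynomial case, there is an equation
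\begin{equation}\label{relation}
\alpha\circ f=\beta\circ g
\end{equation}
with $\alpha$ and $\beta$ non-constant. One might also expect functions with the same Julia set to obey the following restrictions, which Baker found for permutable functions. Here $M(r,f)=\max_{|z|=r}|f(z)|$.

\begin{theorem}[\cite{Ba62}, Theorem 1, and \cite{Ba58}, Satz 7]\label{Baker}
Let $f$ be a {\tef}. Only countably many entire functions are permutable with~$f$. If $g$ is one of them, then $M(r,g)<M(r,f^m)$ for some $m\in\N$ and all large $r$.
\end{theorem}

Our main result is that a common Julia set forces neither a functional equation of this type nor any such bound on the growth.

\begin{theorem}\label{main}
There exist {\tef}s $f_1,f_2,\dots$ and a set $J\neq\C$ such that every finite composition of these functions has Julia set $J$ and, whenever $j\ne k$,
\begin{enumerate}
\item[(a)] the equation $\alpha\circ f_j=\beta\circ f_k$ has no non-constant meromorphic solutions $\alpha,\beta$;
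\item[(b)] for all $m,n\in\N$, the functions $f_j^m$ and $f_k^n$ are algebraically independent and have no common non-linear entire right factor;
\item[(c)] no point has a finite orbit under both $f_j$ and $f_k$;
\item[(d)] for every $m\in\N$, there are arbitrarily large $r$ with $M(r,f_j)>M(r,f_k^m)$.
\end{enumerate}
In particular, $f_1,f_2,\dots$ freely generate a semigroup.
\end{theorem}

These functions are not permutable, so they have no bearing on Baker's question itself. The family in Theorem~\ref{main} is as large as possible, because the first half of Theorem~\ref{Baker} does carry over.

\begin{theorem}\label{countable}
Let $f$ be a {\tef} with $J(f)\ne\C$. Then only countably many entire functions $g$ satisfy $g^{-1}(J(f))=J(f)$. In particular, only countably many satisfy $J(g)=J(f)$.
\end{theorem}

Finally, the phenomenon in Theorem~\ref{main} cannot occur if one of the functions is hyperbolic. The \emph{postsingular set} $P(f)$ is the closure of the union of the forward orbits of the critical and finite asymptotic values of $f$, and $f$ is \emph{hyperbolic} if $P(f)$ is a compact subset of $F(f)$.

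\begin{theorem}\label{hyperbolic}
Let $f$ and $g$ be {\tef}s with $J(f)=J(g)$. If $f$ is hyperbolic, then $f^l\circ g^m=f^n$ for some $l,m,n\in\N$.
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{S3}. The construction starts from the ping-pong argument behind Klein's combination theorem \cite{Ma}. It also uses approximation theory, in the spirit of Eremenko and Lyubich \cite{EL87}, and quasiconformal surgery. The new ingredient is a surgery that changes the Julia set of one function while preserving the ping-pong structure of the whole family. Theorems~\ref{countable} and~\ref{hyperbolic} are proved in Section~\ref{S4}, where we adapt to entire functions Levin's method \cite{Le,LP} of studying local symmetries of Julia sets.

\section{Background on approximation, surgery and Julia sets}

We write $D(z,r)$ for the open disc with centre $z$ and radius $r$. We use Koebe's one-quarter and distortion theorems freely, together with the following results.

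\begin{theorem}[Arakelyan, see \cite{Ga}]\label{Ara}
Let $A\subset\C$ be closed, and suppose that $(\C\cup\{\infty\})\setminus A$ is connected and locally connected at $\infty$. Then every function holomorphic near $A$ is a uniform limit on $A$ of entire functions.
\end{theorem}

The next lemma is the usual consequence of the measurable Riemann mapping theorem, combined with the quasisymmetry of quasiconformal maps of the plane; see \cite{BF}.

\begin{lemma}[Straightening]\label{straight}
Let $G_1,G_2,\dots$ be non-constant quasiregular self-maps of $\C$. Suppose that they all preserve, almost everywhere, a measurable field of ellipses whose ratio of axes is at most $3$. Then there is a quasiconformal homeomorphism $h$ of $\C$, with $h(0)=0$, such that every $h\circ G_j\circ h^{-1}$ is entire. Moreover, there is an absolute constant $C>1$ such that
\begin{equation}\label{qs}
|h(z)|>|h(z')|\quad\text{whenever } |z|>C|z'|.
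\end{equation}
\end{lemma}

\begin{lemma}[Julia sets, see \cite{Ber}]\label{Julia}
Let $f$ be a {\tef}.
\begin{enumerate}
\item[(a)] The set $J(f)$ is perfect, unbounded and completely invariant. It is either $\C$ or nowhere dense, and the repelling periodic points are dense in it.
\item[(b)] If $V$ is an open set that meets $J(f)$, and $K$ is a compact set that does not contain the (at most one) exceptional point of $f$, then $f^n(V)\supset K$ for all large $n$.
\item[(c)] \textup{(T\"opfer)} There is no point near which $J(f)$ is an analytic arc.
\item[(d)] If $f^k(p)=p$ and $\lambda=(f^k)'(p)$ satisfies $|\lambda|>1$, then there is a {\tef} $L$, the \emph{Poincar\'e function} at $p$, with $L(0)=p$, $L'(0)\ne0$ and $L(\lambda z)=f^k(L(z))$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem~\ref{main}}\label{S3}

We first construct entire functions that are close to translations outside disjoint families of horizontal strips. They have a common invariant open set $W$ in which all grand orbits are trees, but there is no reason for their Julia sets to agree. We then modify the functions infinitely often, each time in a thin corridor in $W$ far from the origin, so as to force a given disc to meet a given Julia set. The set $W$ shrinks in this process, and the closures of its successive versions intersect in the common Julia set.

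Let $H=(H_j)_{j\in\N}$ be a sequence of non-constant quasiregular self-maps of $\C$. The graph $\Gamma(H)$ has vertex set $\C$ and, for each $z\in\C$ and $j\in\N$, an edge $[z,j]$ with \emph{label} $j$ that joins $z$ to $H_j(z)$. Loops and double edges count as cycles. We call the connected components of this graph \emph{classes}; each class is countable. A \emph{forward walk} is a sequence $(z_n)$ with $z_{n+1}=H_{j_n}(z_n)$, which traverses the edges $[z_n,j_n]$.

Given sets $X_j\subset\C$, we put $T_j=\C\setminus X_j$ and direct the edge $[z,j]$
\[
\text{from $z$ to $H_j(z)$ if } z\in X_j,\qquad \text{from $H_j(z)$ to $z$ if } z\in T_j.
\]
Suppose that at most one edge leaves each vertex. If an edge leaves $z$, then its other end is the \emph{parent} of $z$, and $z$ is a \emph{child} of that point. Otherwise $z$ is a \emph{root}. The \emph{chain} of $z$ is obtained by starting at $z$ and passing to parents for as long as possible.

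\begin{lemma}[Trees]\label{trees}
Suppose that at most one edge leaves each vertex. Then each class contains at most one cycle. A class that contains a root is a tree, and all its chains end at that root. A forward walk in such a class never repeats a vertex, and after finitely many steps it always passes from parent to child.
\end{lemma}

\begin{proof}
A finite connected subgraph with $v$ vertices has at most $v$ edges, and at most $v-1$ if it contains a root. This bounds the number of cycles. Following a simple path from a root, we see that each of its edges in turn is directed towards the root. A forward walk in a tree cannot backtrack, since $[z,j]$ is always traversed from $z$ to $H_j(z)$. So it is a simple path, and eventually moves away from the root.
\end{proof}

A \emph{configuration} $(H,X,R)$ consists of maps $H_j$ and Borel sets $X_j$ as above, together with an open horizontal strip $R$ of finite width, subject to four conditions. In these, $W$ denotes the union of the classes that meet $R$.
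\begin{enumerate}
\item[(C1)] Each $H_j$ is smooth, satisfies $|\ov\partial H_j|\le\frac12|\partial H_j|$, and is holomorphic near every point of $W$.
\item[(C2)] At most one edge leaves each vertex, and every point of $R$ is a root.
\item[(C3)] For each $j$ we have $W\cap\partial X_j=\emptyset$, and $H_j(z)\to\infty$ as $z\to\infty$ in $W\cap T_j$.
\item[(C4)] Every infinite forward walk $(z_n)$ in $W$ satisfies $\im z_n\to+\infty$.
\end{enumerate}
The set $W$ is open and completely invariant under each $H_j$. By (C2), $H_j$ is injective on $T_j$. By (C3), the sets $W\cap X_j$ and $W\cap T_j$ are open, so any connected subset of $W$ lies in one of them.

\begin{proposition}[Starting configuration]\label{start}
There is a configuration $(F,X,R_0)$, with associated set $W_0$, in which each $F_j$ is a {\tef} and the following hold.
\begin{enumerate}
\item[(a)] The complement of $W_0$ contains an open strip $D_0$ of roots, and horizontal lines of arbitrarily large height.
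\item[(b)] If $j\neq k$, then there are points $x,x'\notin W_0$ and holomorphic germs $\tau$ at $x$ and $\tau'$ at $x'$ such that $\tau(x)=x'$, $F_k\circ\tau=F_k$, $F_j\circ\tau'=F_j$, and $x$ is an attracting fixed point of $\tau'\circ\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\in\Z$, put $y_n=10n|n|$ and $\Sigma_n=\{z:|\im z-y_n|<3\}$. Partition $\Z$ into sets $N_1,N_2,\dots$, each unbounded above and below, and put $X_j=\bigcup_{n\in N_j}\Sigma_n$. Each component $P$ of $T_j$ is a closed strip of finite width.

The gaps between consecutive strips $\Sigma_n$ become arbitrarily wide. So we can choose numbers $b=b(j,P)>0$ such that $\im z+b\ge|\im z|+2$ on $P$, and the closed $1$-neighbourhoods of the strips $P+ib$ lie in distinct components of $\{\im z>10\}\setminus\bigcup_n\ov{\Sigma_n}$. Define $u_j(z)=z+ib(j,P)$ on the closed $2$-neighbourhood of $P$.

Next, for each ordered pair $(j,k)$ with $j\ne k$, choose a different $n\in N_j$ and put $c_{jk}=iy_n$. Then $c_{kj}\in T_j$, so we can define
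\[
u_j(z)=u_j(c_{kj})+100(z-c_{jk})\quad\text{on }\ov{D(c_{jk},1/2)}.
\]
By Theorem~\ref{Ara}, there is an entire function $F_j$ with $|F_j-u_j|<1/2$ wherever $u_j$ is defined. Cauchy's estimate gives $|F_j'-1|<1$ on each $P$, so $F_j$ is injective on $P$. Also,
\begin{equation}\label{up}
\im F_j(z)\ge|\im z|+1\quad\text{and}\quad|\re F_j(z)-\re z|<1,\quad\text{for } z\in T_j.
\end{equation}
Since $F_j(z)-z$ is bounded on a strip but not on $T_j$, the function $F_j$ is transcendental.

All the sets $X_j$ and $F_j(P)$ are pairwise disjoint, so at most one edge leaves each vertex. The points of
\[
R_0=\{4<\im z<5\},\qquad D_0=\{5<\im z<6\}
\]
and of the lines in $\partial\Sigma_n$ are roots. This gives (C1), (C2), part (a) and the first half of (C3). The second half of (C3), and (C4), follow from \eqref{up} and Lemma~\ref{trees}.

For $z\in D(c_{kj},1/2)$ we have $|F_j(z)-u_j(c_{kj})|<1$. By Rouch\'e's theorem, $F_j$ takes the value $F_j(z)$ exactly once in $D(c_{jk},1/4)$. This defines a holomorphic map $\tau':D(c_{kj},1/2)\to D(c_{jk},1/4)$ with $F_j\circ\tau'=F_j$. Interchanging $j$ and $k$ gives a map $\tau$ with $F_k\circ\tau=F_k$. Then $\tau'\circ\tau$ maps $D(c_{jk},1/2)$ into $D(c_{jk},1/4)$, so it has an attracting fixed point $x$. The distinct points $x$ and $x'=\tau(x)$ are joined by a path with label $j$ and by a path with label $k$. Hence their class is not a tree, and lies outside $W_0$.
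\end{proof}

We next show that a dense set of points of $W$ can be joined to $\infty$ by corridors along which the chains move in parallel. The proof uses the length--area argument of Gross's star theorem \cite{Ne}. Put $S=\{\zeta:|\im\zeta|<4\}$.

\begin{proposition}[Corridors]\label{corridor}
Let $(H,X,R)$ be a configuration and let $N\subset W$ be non-empty and open. Then there are $m\ge0$ and univalent maps $\psi_0,\dots,\psi_m:S\to W$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\psi_m(0)\in N$ and $\psi_0(S)\subset R$, and $R\setminus\psi_0(S)$ contains a closed horizontal strip of positive width.
\item[(b)] For $1\le\nu\le m$ there is a label $l=l_\nu$ such that either
\begin{enumerate}
\item[(i)] $\psi_{\nu-1}(S)\subset T_l$ and $\psi_\nu=H_l\circ\psi_{\nu-1}$, or
\item[(ii)] $\psi_\nu(S)\subset X_l$ and $\psi_{\nu-1}=H_l\circ\psi_\nu$.
\end{enumerate}
Thus $\psi_m(\zeta),\dots,\psi_0(\zeta)$ is the chain of $\psi_m(\zeta)$.
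\item[(c)] For each $\nu$, we have $\psi_\nu(\zeta)\to\infty$ as $\re\zeta\to+\infty$ in $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a class in $W$ \emph{critical} if it contains a critical point of some $H_j$. There are only countably many such classes. Choose $u_m\in N$ in a non-critical class, and let $u_m,\dots,u_0$ be its chain, so that $u_0\in R$. On a small disc $D(u_0,\delta)\subset R$ there are univalent maps $\varphi_0=\mathrm{id},\varphi_1,\dots,\varphi_m$, related as in (b), such that $\varphi_\nu(u_0)=u_\nu$ and $\varphi_m$ takes values in $N$.

We continue these maps analytically along the rays
\[
\rho_y=\{u_0+iy+t:t\ge0\}\subset R,\qquad |y|<\delta.
\]
As long as $\varphi_0,\dots,\varphi_\nu$ can be continued, they take values in $W$ and remain related as in (b). This follows from the complete invariance of $W$, from (C1) and from (C3).

We claim that, for almost every $y$, all the maps can be continued along the whole of $\rho_y$. We argue by induction on $\nu$, the step being immediate in case (i). In case (ii), discard the countably many rays that meet a critical class. Suppose that $\varphi_0,\dots,\varphi_{\nu-1}$ can be continued along $\rho_y$, but that $\varphi_\nu$ can be continued only for $t<t_0<\infty$. Then $\varphi_\nu\to\infty$ as $t\to t_0$. Indeed, $H_l$ would be univalent near any finite limit point, and we could continue further.

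Let $\Omega$ be the open set of points $u_0+iy+t$, with $|y|<\delta$ and $t>0$, up to which $\varphi_0,\dots,\varphi_\nu$ can be continued along $\rho_y$. The map $\varphi_\nu$ is holomorphic in $\Omega$. It is also injective there, because $u$ is the root of the class of $\varphi_\nu(u)$. With $\sigma(z)=\big((2+|z|)\log(2+|z|)\big)^{-1}$, we therefore have
\[
\iint_\Omega\sigma(\varphi_\nu)^2|\varphi_\nu'|^2\le\iint_\C\sigma^2<\infty.
\]
By Fubini's theorem and the Cauchy--Schwarz inequality, for almost every $y$ the image of each bounded segment of $\rho_y\cap\Omega$ has finite $\sigma$-length. Since a curve tending to $\infty$ has infinite $\sigma$-length, the claim follows.

Fix such a $y$ and put $u=u_0+iy$. The maps $\varphi_\nu$ are univalent in a neighbourhood of $\rho_y$. Each of them tends to $\infty$ along $\rho_y$, by induction, using (C3) in case (i) and the continuity of $H_l$ in case (ii). Let
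\[
U=\{u+t+is:\ t>-d(0),\ |s|<d(|t|)\},
\]
where $d$ is a positive, continuous, decreasing function. We take $d$ so small that $U$ lies in this neighbourhood, $R\setminus U$ contains a closed strip, and $|\varphi_\nu(u+t+is)-\varphi_\nu(u+t)|<1$ throughout $U$ for each $\nu$. As $U$ is a Jordan domain on the sphere, there is a conformal map $\chi:S\to U$ with $\chi(0)=u$ and $\chi(\zeta)\to\infty$ as $\re\zeta\to+\infty$. The maps $\psi_\nu=\varphi_\nu\circ\chi$ have the required properties.
\end{proof}

The main step of the construction is the following proposition. It allows us to send a point of $W$ to any value we choose and still have a configuration.

\begin{proposition}[Surgery]\label{surgery}
Let $(H,X,R)$ be a configuration, let $j\in\N$, and let $N\subset W\cap T_j$ be non-empty and open. Then there are a point $z^*\in N$ and a closed connected set $K\subset W$, which contains $z^*$ and meets each class at most once, with the following property. For every $a\in\C$ there is a configuration $(\wt H,\wt X,\wt R)$, with associated set $\wt W$, such that:
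\begin{enumerate}
\item[(a)] $\wt H_j(z^*)=a$, $\wt H_j=H_j$ outside $K$, and $\wt H_k=H_k$ for $k\ne j$;
\item[(b)] the closure of $\wt R$ lies in $R$, we have $\wt W\subset W$, and the chains of points outside $W$ are unchanged;
\item[(c)] there is a closed set $Q\subset K\setminus\wt W$ such that $\wt H_j$ is holomorphic near each point of $K\setminus Q$ and is a diffeomorphism near each point of $Q$; for $z\in Q$, the edge $[z,j]$ is still directed towards $z$ and the chain of $z$ is unchanged.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\psi_0,\dots,\psi_m$ from Proposition~\ref{corridor}, and put
\begin{gather*}
S_1=\{\re\zeta>-1,\ |\im\zeta|<2\},\qquad S_2=\{\re\zeta\ge-2,\ |\im\zeta|\le3\},\\
z^*=\psi_m(0),\qquad K=\psi_m(S_2),\qquad Q=\psi_m(S_2\setminus S_1).
\end{gather*}
By Proposition~\ref{corridor}(c), each $\psi_\nu$ is proper on $S_2$, so $K$ and $Q$ are closed. The set $K$ meets each class at most once, because $\psi_m(\zeta)$ has root $\psi_0(\zeta)$.

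Since $\psi_m(S)$ is connected, it lies in $T_j$. Hence $\Psi=H_j\circ\psi_m$ is univalent, and $\Psi(\zeta)$ is a child of $\psi_m(\zeta)$. The sets $\psi_0(S),\dots,\psi_m(S),\Psi(S)$ are pairwise disjoint, as their points lie at different distances from their roots.

\smallskip
\emph{The new map.} Let $\eta$ be a smooth function with bounded gradient, equal to $1$ on $S_1$ and to $0$ outside $S_2$. For large $t>0$, put
\[
\Delta(\zeta)=(a-\Psi(0))\,\eta(\zeta)\exp\big(t(e^\zeta-1)\big).
\]
Define $\wt H_j=(\Psi+\Delta)\circ\psi_m^{-1}$ on $\psi_m(S)$, and $\wt H_j=H_j$ elsewhere. Then $\wt H_j$ is smooth, is holomorphic on $\psi_m(S_1)=K\setminus Q$, and satisfies (a).

Let $S'$ be the $\frac1{10}$-neighbourhood of $S_2\setminus S_1$. Each point of $S'$ satisfies $\re\zeta\le-0.9$ or $1.9\le|\im\zeta|\le3.1$, so
\[
\re(e^\zeta-1)\le-\tfrac14\big(1+e^{\re\zeta}\big)\quad\text{on }S'.
\]
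By the distortion theorem, $|\Psi'(\zeta)|\ge c_1e^{-c_2\re\zeta}$ on $S'$, for some $c_1,c_2>0$. Thus, given $\varepsilon>0$, we can take $t$ so large that
\begin{equation}\label{small}
|\Delta|+|\nabla\Delta|\le\varepsilon|\Psi'|\quad\text{on }S'.
\end{equation}
If $\varepsilon$ is small, then $\wt H_j$ is a diffeomorphism near each point of $Q$, and $|\ov\partial\wt H_j|\le\frac12|\partial\wt H_j|$ everywhere.

We claim that also, for small $\varepsilon$,
\begin{equation}\label{inj}
\wt H_j\text{ maps }\psi_m(S\setminus S_1)\text{ injectively into }\Psi(S).
\end{equation}
By \eqref{small} and Koebe's theorems, applied in the discs $D(\zeta,1)$ with $\zeta\in S_2\setminus S_1$, we can write $\Psi+\Delta=\Psi\circ\theta$ on $S\setminus S_1$. Here $\theta$ takes values in $S$, $|\theta(\zeta)-\zeta|<\frac1{20}$, and $\theta$ is the identity outside $S_2$. Suppose that $\theta(\zeta)=\theta(\zeta')$, with $\zeta\in S_2\setminus S_1$. Then $\zeta'\in D(\zeta,\frac1{10})\subset S'$, and there are absolute constants $c_3,c_4>0$ such that
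\[
c_3|\Psi'(\zeta)||\zeta-\zeta'|\le|\Psi(\zeta)-\Psi(\zeta')|=|\Delta(\zeta)-\Delta(\zeta')|\le c_4\varepsilon|\Psi'(\zeta)||\zeta-\zeta'|.
\]
Hence $\zeta=\zeta'$, which proves \eqref{inj}.

\smallskip
\emph{The new directions.} For each $\zeta\in S_1$, we reverse the $m$ edges in the chain of $\psi_m(\zeta)$, and direct the edge $[\psi_m(\zeta),j]$ away from $\psi_m(\zeta)$. In other words, the sets $\wt X_l$ are obtained as follows. We add $\psi_m(S_1)$ to $X_j$. For each $\nu$, we add $\psi_{\nu-1}(S_1)$ to $X_{l_\nu}$ in case (i), and remove $\psi_\nu(S_1)$ from $X_{l_\nu}$ in case (ii). Let $\wt R$ be an open horizontal strip whose closure lies in $R\setminus\psi_0(S)$.

We check (C2). A point $\psi_\nu(\zeta)$ with $\zeta\in S_1$ loses the edge that left it, if there was one, and acquires exactly one new such edge. A point of $\Psi(S)$ loses the edge that left it and acquires at most one, by \eqref{inj}. The edges leaving all other points are unchanged. This proves (C2).

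It also shows that the chains of points outside $W$ are unchanged. These chains do not reach $\wt R$, so $\wt W\subset W$. Likewise, the chain of $\psi_\nu(\zeta)$ is unchanged if $\zeta\notin S_1$, and it ends at the root $\psi_0(\zeta)\notin\wt R$. Hence
\begin{equation}\label{out}
\wt W\cap\psi_\nu(S\setminus S_1)=\emptyset,\quad\text{for }0\le\nu\le m.
\end{equation}
We now have (b), (c) and (C1).

The first half of (C3) follows from \eqref{out}, since $\partial\wt X_l\subset\partial X_l\cup\bigcup_\nu\psi_\nu(\partial S_1)$. For the second half, note that $\wt H_l=H_l$ on $\wt W\cap\wt T_l$. This set is covered by $W\cap T_l$ and finitely many sets $\psi_\nu(S_1)$ on which $H_l\circ\psi_\nu=\psi_{\nu-1}$. If $\psi_\nu(\zeta)\to\infty$ with $\zeta\in S_1$, then $\re\zeta\to+\infty$, and so $\psi_{\nu-1}(\zeta)\to\infty$, as required.

Finally, consider an infinite forward walk for $\wt H$ in $\wt W$. It avoids $Q$, and it can traverse an edge $[z,j]$ with $z\in K\setminus Q$ only from child to parent. By Lemma~\ref{trees}, this happens only finitely often. So a tail of the walk is a forward walk for $H$ in $W$, and (C4) follows.
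\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For a word $w=(j_1,\dots,j_s)$, write $H_w=H_{j_s}\circ\dots\circ H_{j_1}$, and similarly for other sequences of maps. For each $w$, fix a repelling periodic point $p_w$ of $F_w$. By Lemma~\ref{trees}, the class of $p_w$ lies outside $W_0$.

\smallskip
\emph{The induction.} Fix a countable base of discs $B$ for the topology of $\C$. Make a list of tasks that contains every pair $(B,w)$, and contains every triple $(j,k,m)$ with $j\ne k$ infinitely often. Starting from Proposition~\ref{start}, we define configurations $(H^{(n)},X^{(n)},R_n)$ with associated sets $W_0\supset W_1\supset\cdots$.

In passing from stage $n$ to stage $n+1$ we perform the $n$th task, using Proposition~\ref{surgery} at most once. We denote its sets $K$ and $Q$ by $K_n$ and $Q_n$, taking them to be empty if it is not used. We require that $K_n\subset\{\im z>Y_n\}$, where $Y_n\ge n$ is as large as earlier steps demand. Since $K_n$ is a connected subset of $W_0$, it is enough to choose $N$ above a sufficiently high line from Proposition~\ref{start}(a). In describing the tasks we write $H$ for $H^{(n)}$ and $T_j$ for $T_j^{(n)}$.

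Suppose that the task is $(B,w)$, and let $j$ be the first letter of $w$. If $B\cap W_n=\emptyset$, then we do nothing. Otherwise, take $z\in B\cap W_n$. By Lemma~\ref{trees} and (C4), for large $t$ the point $H_w^t(z)$ lies in $T_j$ and is as high as we wish. Let $N$ be a small neighbourhood of it contained in the open set $H_w^t(B\cap W_n)\cap T_j$, and apply Proposition~\ref{surgery} with $a=F_j(p_w)$.

We have $z^*=H_w^t(z_B)$ for some $z_B\in B\cap W_n$. The points before $z^*$ on the forward walk from $z_B$ belong to the class of $z^*$ and differ from $z^*$, so they are not in $K_n$. Since the maps are never altered outside $W_0$, we obtain
\begin{equation}\label{hit}
\big(H^{(n+1)}_w\big)^{t+1}(z_B)=F_w(p_w).
\end{equation}
The new class of $z_B$ contains a cycle, so it lies outside $W_{n+1}$. Therefore \eqref{hit} remains true at all later stages.

Suppose that the task is $(j,k,m)$. Iterating $H_j$ on a point of $W_n$, we find a sufficiently high open set $N\subset W_n\cap T_j$. With $C$ as in \eqref{qs}, we apply Proposition~\ref{surgery} with a value $a$ such that
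\begin{equation}\label{big}
|a|>C\max\{|H_k^m(z)|:|z|\le C|z^*|\}.
\end{equation}
We require all later surgeries to take place outside a disc that contains the sets $H_k^l(\{|z|\le C|z^*|\})$ for $0\le l\le m$.

The closed sets $K_n$ form a locally finite family. So the maps $H_j^{(n)}$ stabilise on every compact set, and converge to smooth quasiregular maps $G_j$. We have $G_j=F_j$ near every point outside $W_0$. Every finite subgraph of $\Gamma(G)$ is a subgraph of $\Gamma(H^{(n)})$ for all large $n$. It follows from Lemma~\ref{trees} that
\begin{equation}\label{limit}
\begin{gathered}
\text{each class of $\Gamma(G)$ contains at most one cycle,}\\
\text{and the classes that meet $D_0$ are trees.}
\end{gathered}
\end{equation}

\smallskip
\emph{Straightening.} We call $[z,j]$ a \emph{collar edge} if $z\in Q_n$ and $j$ is the label used at step $n$. If $[z,j]$ is not a collar edge, then $G_j$ is holomorphic near $z$. Call a point \emph{settled} if it lies outside some $W_n$. By Proposition~\ref{surgery}(b), the chain of a settled point is the same at all late stages, and we refer to this as its chain.

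A collar edge from step $n$ is directed towards a point $z\in Q_n\subset W_n\setminus W_{n+1}$. By Proposition~\ref{surgery}(c), the chain of $z$ is finite, lies in $W_n\setminus W_{n+1}$, and contains no other point of $K_n$. It therefore contains no collar edge from any step. Consequently, the chain of a settled point contains at most one collar edge, and it is finite if it contains one.

Discard the countably many classes of $\Gamma(G)$ that contain a critical point of some $G_j$. Suppose that a remaining point is settled and that its chain contains a collar edge. We then assign to it the ellipse obtained by transporting a circle from the root along the chain, using the derivatives of the maps $G_j$ and their inverses. To all other points we assign circles. This field is Borel measurable, and its ratio of axes is at most $3$, by (C1).

The field is invariant along every edge of $\Gamma(G)$. Indeed, the two ends of an edge are either both settled or both unsettled. In the first case the edge is the first one in the chain of one of its ends, and invariance holds by construction. In the second case it is not a collar edge, and both ends carry circles. Lemma~\ref{straight} now gives a map $h$ such that the functions
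\[
f_j=h\circ G_j\circ h^{-1}
\]
are entire.

\smallskip
\emph{The Julia sets.} Put $V_n=\C\setminus\ov{W_n}$ and $V=\bigcup_nV_n$. The maps $H_j^{(n)}$ are open and $W_n$ is completely invariant under them, so $H^{(n)}_j(V_n)\subset V_n$. Moreover, $G_j=H_j^{(n)}$ on $V_n$. Hence $G_j(V)\subset V$ for all $j$. The open set $V$ contains $D_0$. It omits a horizontal line $\ell$, namely any line in the intersection of the nested strips $R_n$, which is non-empty by Proposition~\ref{surgery}(b). By Montel's theorem, $h(V)\subset F(f_w)$ for every word $w$.

Conversely, let $z\notin V$ and let $B$ be a disc of the base that contains $z$. Then $B$ meets every $W_n$. So, by \eqref{hit}, some point of $B$ is mapped by an iterate of $G_w$ into the cycle of $p_w$. Near this cycle we have $G_w=F_w$, so its image under $h$ is a repelling cycle of $f_w$. Hence $h(B)$ meets $J(f_w)$, and it follows that $h(z)\in J(f_w)$. We conclude that
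\[
J(f_w)=J:=h(\C\setminus V)\neq\C,\quad\text{for every word }w.
\]
Since $J\supset h(\ell)$ is unbounded, the functions $f_j$ are transcendental.

\smallskip
\emph{Independence.} Let $j\ne k$. Suppose that $\alpha\circ f_j=\beta\circ f_k$, and put
\[
\Theta=\alpha\circ h\circ G_j=\beta\circ h\circ G_k.
\]
Near the points $x$ and $x'$ of Proposition~\ref{start}(b) we have $G_j=F_j$ and $G_k=F_k$. So $\Theta\circ\tau'\circ\tau=\Theta$ near $x$. As $x$ is attracting, $\Theta$ is constant near $x$, and hence $\alpha$ and $\beta$ are constant. This proves (a). If two different words gave the same function, then cancelling their common initial letters would yield either an equation excluded by (a), or a transcendental function equal to the identity. So the semigroup is free.

For (b), put $u=f_j^m$ and $v=f_k^n$. Two distinct points of a tree cannot be joined both by a path with label $j$ and by a path with label $k$. So, by \eqref{limit},
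\begin{equation}\label{sep}
z\in h(D_0),\quad u(z')=u(z),\quad v(z')=v(z)\quad\Longrightarrow\quad z'=z.
\end{equation}
A common non-linear entire right factor of $u$ and $v$ would contradict \eqref{sep} for all but countably many $z\in h(D_0)$. Suppose that $\Pi(u,v)\equiv0$ for a non-zero polynomial $\Pi$. Choose $z\in h(D_0)$ such that the fibre $u^{-1}(u(z))$ is infinite and $\Pi(u(z),\cdot)\not\equiv0$. This fibre lies in a tree, so by the same argument $v$ is injective on it. But $v$ takes only finitely many values there, which is a contradiction.

A point with a finite orbit under both $f_j$ and $f_k$ would give a class containing a cycle with label $j$ and a cycle with label $k$. Thus (c) follows from \eqref{limit}.

Finally, consider a step at which the task was $(j,k,m)$, and put $r=|h(z^*)|$. If $|h(z)|\le r$, then $|z|\le C|z^*|$, by \eqref{qs}. So $|h(a)|>|h(G_k^m(z))|$, by \eqref{big} and \eqref{qs}. Since $G_j(z^*)=a$, we obtain
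\[
M(r,f_j)\ge|h(a)|>M(r,f_k^m).
\]
The task occurs infinitely often and the corresponding points $z^*$ tend to $\infty$, so (d) holds.
\end{proof}

\section{Proofs of Theorems~\ref{countable} and~\ref{hyperbolic}}\label{S4}

A \emph{symmetry} of a closed set $E\subset\C$ is a non-constant holomorphic function $\varphi$ on a domain $D$ such that $\varphi^{-1}(E)=E\cap D$. Compositions and inverse branches of symmetries are symmetries. Both theorems follow from the next result, a transcendental version of Levin's finiteness theorem \cite{Le}. The idea of rescaling at a repelling point is taken from his work.

\begin{proposition}[Discreteness of symmetries]\label{discrete}
Let $f$ be a {\tef} with $J=J(f)\ne\C$, and let $D$ be a domain that meets $J$. If a sequence of symmetries $\varphi_n$ of $J$ converges locally uniformly in $D$ to a non-constant function, then it is eventually constant.
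\end{proposition}

\begin{proof}
Suppose not. Since $J$ is perfect, the limit function is univalent near some point of $J\cap D$. On a small disc about this point, a subsequence of the maps $\varphi_{n+1}^{-1}\circ\varphi_n$ gives univalent symmetries $\sigma_n\ne\mathrm{id}$ that tend to the identity.

Let $p$ be a repelling periodic point in this disc, and take $k$, $\lambda$ and $L$ as in Lemma~\ref{Julia}(d). The set $E=L^{-1}(J)$ is closed and nowhere dense, and $\lambda E=E$. The maps $\tau_n=L^{-1}\circ\sigma_n\circ L$ are symmetries of $E$ near $0$.

We first show that we may assume that $\sigma_n(p)\ne p$ for all $n$. If no subsequence has this property, then $\tau_n(0)=0$ for large $n$. If infinitely many of these $\tau_n$ are linear, then they fix no other point, and we replace $p$ by a nearby repelling periodic point. Otherwise some $\tau_n$ has the form $\mu z+cz^s+\cdots$, with $c\ne0$ and $s\ge2$. The maps
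\[
\tau^{(m)}(z)=\lambda^m\tau_n(\lambda^{-m}z)=\mu z+c\lambda^{-m(s-1)}z^s(1+o(1)),\quad m\to\infty,
\]
are then symmetries of $E$. The symmetries $(\tau^{(m+1)})^{-1}\circ\tau^{(m)}$ tend to the identity, and move any given point $z\neq0$ when $m$ is large. We transport them by $L$, use them in place of the $\sigma_n$, and again replace $p$ by a nearby repelling periodic point.

Thus $a_n=\tau_n(0)\ne0$ and $a_n\to0$. Choose $m_n$ with $1\le|\lambda^{m_n}a_n|<|\lambda|$, and pass to a subsequence along which $\lambda^{m_n}a_n\to a$. Since $\tau_n'\to1$ near $0$, we have
\[
\lambda^{m_n}\tau_n(\lambda^{-m_n}z)\to z+a,
\]
locally uniformly in $\C$. These maps and their inverses preserve the closed set $E$, so $E+a=E$. The closed group of translations that preserve $E$ therefore contains $\lambda^{-m}a$ for all $m$, and so it contains a line. After rotating the variable of $L$, we have
\[
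E=\R+iE',
\]
where $E'\subset\R$ is closed and nowhere dense, and contains $0$. By Lemma~\ref{Julia}(c), the point $0$ is not isolated in $E'$.

Choose $x\in\R$ such that $b=L(x)$ is not a critical value of $L$, and such that $L^{-1}(b)$ and $f^{-k}(b)$ are infinite. For each $z\in L^{-1}(b)$ there is a conformal germ $\tau$ with $\tau(x)=z$ and $L\circ\tau=L$. This germ is a symmetry of $E$, and connected subsets of $E$ are horizontal. Hence $\im\tau'$ vanishes on a sequence of horizontal segments that accumulate on the real axis near $x$, and so it vanishes identically.

Therefore $\tau$ is affine with real slope, and $L\circ\tau=L$ in $\C$. The slope is $\pm1$, since a non-constant entire function cannot be invariant under a contraction. So the infinite set $L^{-1}(b)$ consists of at most two cosets of the group of periods of $L$, and this group must be $\omega\Z$ for some $\omega\neq0$. It follows that the set
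\[
L^{-1}(f^{-k}(b))=\lambda^{-1}L^{-1}(b)
\]
has $O(r)$ points in $D(0,r)$. However, $L$ omits at most one value, so this set contains infinitely many cosets of $\omega\Z$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{countable}]
An entire function $g$ with $g^{-1}(J(f))=J(f)$ is a symmetry of $J(f)$. By Proposition~\ref{discrete}, these functions form a discrete subset of the space of entire functions, with the topology of locally uniform convergence. This space is separable and metrizable, so the subset is countable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyperbolic}]
Put $J=J(f)=J(g)$. Since $P(f)$ is non-empty, we have $J\ne\C$. Let $q$ be a repelling periodic point of $g$, with period $k$, multiplier $\lambda$ and Poincar\'e function $L$. Put $z_n=f^n(q)$.

We first show that $z_n$ does not tend to $\infty$. Suppose that it does, and choose $r$ with $P(f)\subset D(0,r)$. For large $n$, write $z_n=e^{\zeta_n}$ and $\rho_n=\re\zeta_n-\log r$, so that $\rho_n\to\infty$. The transcendental function $f^n$ has no singular values in $\{|z|>r\}$, so each component of the preimage of this set is mapped onto it as a universal covering \cite[Section~2]{EL92}. Hence there is a univalent map $\chi_n$ on $\{\re\zeta>\log r\}$ with $f^n\circ\chi_n=\exp$ and $\chi_n(\zeta_n)=q$.

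Put $s_n=\rho_n|\chi_n'(\zeta_n)|$. By the one-quarter theorem, $|f^n|>r$ on $D(q,s_n/4)$, so $s_n\to0$ by Lemma~\ref{Julia}(b). The map $\sigma_n(z)=\chi_n(\chi_n^{-1}(z)+2\pi i)$ has no fixed points, and it is a symmetry of $J$ because $f^n\circ\sigma_n=f^n$. By the distortion theorem,
\[
|\sigma_n(z)-z|=O(s_n/\rho_n)\quad\text{on }D(q,s_n/8).
\]
Choose $m_n$ with $1\le|\lambda|^{m_n}s_n<|\lambda|$. The maps $\lambda^{m_n}L^{-1}(\sigma_n(L(\lambda^{-m_n}z)))$ are symmetries of $L^{-1}(J)$ on a fixed disc about $0$. They tend to the identity, but none of them is the identity. Transporting them by $L$ and interlacing them with the identity, we contradict Proposition~\ref{discrete}.

So $(z_n)$ has a bounded subsequence, to which we restrict $n$ from now on. Put $\delta=\dist(J,P(f))>0$. Let $\chi_n$ now be the branch of $f^{-n}$ on $D(z_n,\delta)$ that takes $z_n$ to $q$, and put $s_n=|\chi_n'(z_n)|$. Then $f^n$ maps $D(q,\delta s_n/4)$ into $D(z_n,\delta)$, so again $s_n\to0$. With $m_n$ chosen as before, the functions
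\[
\Theta_n(z)=f^n(L(\lambda^{-m_n}z))
\]
are uniformly bounded on a fixed disc about $0$, and $|\Theta_n'(0)|>|L'(0)|/|\lambda|$. A subsequence therefore converges to a non-constant function.

The maps $\Theta_n\circ L^{-1}$ are symmetries of $J$ near $q$. By Proposition~\ref{discrete}, we have $\Theta_l=\Theta_n$ for some $l<n$ with $m_l<m_n$. Replacing $z$ by $\lambda^{m_n}z$ gives
\[
f^n\circ L=f^l\circ g^{k(m_n-m_l)}\circ L,
\]
and the theorem follows.
\end{proof}

We close with one more consequence of Proposition~\ref{discrete}. It is a counterpart of Baker's result \cite{Ba58} that a {\tef} is never permutable with a non-linear polynomial.

\begin{corollary}[No polynomial symmetries]
Let $f$ be a {\tef} with $J(f)\neq\C$. Then no polynomial $p$ of degree $d\ge2$ satisfies $p^{-1}(J(f))=J(f)$.
\end{corollary}

\begin{proof}
Let $\beta$ be a B\"ottcher coordinate for $p$ near $\infty$. The maps $\sigma_n=\beta^{-1}(e^{2\pi i/d^n}\beta)$ are distinct, tend to the identity, and satisfy $p^n\circ\sigma_n=p^n$. If $p^{-1}(J(f))=J(f)$, then they are symmetries of $J(f)$. Since $J(f)$ is unbounded, this contradicts Proposition~\ref{discrete}.
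\end{proof}

The Julia set in Theorem~\ref{main} contains the unbounded curve $h(\ell)$, so the functions $f_j$ have no multiply connected wandering domains; see \cite{Ba84}. It was shown in \cite{BRS} that if one of two permutable functions has such a domain, then the two functions have infinitely many of them in common. We do not know whether $J(f)=J(g)\neq\C$ implies an equation of the form \eqref{relation} when $f$ has a multiply connected wandering domain, or when $f$ is only assumed to have a bounded set of singular values.

\begin{thebibliography}{99}

\bibitem{Ba58} I.~N. Baker, Zusammensetzungen ganzer Funktionen, \emph{Math. Z.} 69 (1958), 121--163.

\bibitem{Ba62} I.~N. Baker, Permutable entire functions, \emph{Math. Z.} 79 (1962), 243--249.

\bibitem{Ba84} I.~N. Baker, Wandering domains in the iteration of entire functions, \emph{Proc. London Math. Soc.} (3) 49 (1984), 563--576.

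\bibitem{BE} I.~N. Baker and A. Eremenko, A problem on Julia sets, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 12 (1987), 229--236.

\bibitem{Bea} A.~F. Beardon, Polynomials with identical Julia sets, \emph{Complex Variables Theory Appl.} 17 (1992), 195--200.

\bibitem{BRS} A.~M. Benini, P.~J. Rippon and G.~M. Stallard, Permutable entire functions and multiply connected wandering domains, \emph{Adv. Math.} 287 (2016), 451--462.

\bibitem{Ber} W. Bergweiler, Iteration of meromorphic functions, \emph{Bull. Amer. Math. Soc.} 29 (1993), 151--188.

\bibitem{BH} W. Bergweiler and A. Hinkkanen, On semiconjugation of entire functions, \emph{Math. Proc. Cambridge Philos. Soc.} 126 (1999), 565--574.

\bibitem{BR} W. Bergweiler and L. Rempe, The escaping set in transcendental dynamics, arXiv:2507.11370.

\bibitem{BF} B. Branner and N. Fagella, \emph{Quasiconformal surgery in holomorphic dynamics}, Cambridge University Press, 2014.

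\bibitem{Di} T.-C. Dinh, Remarque sur les fonctions ayant le m\^eme ensemble de Julia, arXiv:math/9912044.

\bibitem{DFG} R. Dujardin, C. Favre and T. Gauthier, When do two rational functions have locally biholomorphic Julia sets?, arXiv:2201.04116.

\bibitem{EL87} A.~E. Eremenko and M.~Yu. Lyubich, Examples of entire functions with pathological dynamics, \emph{J. London Math. Soc.} (2) 36 (1987), 458--468.

\bibitem{EL92} A.~E. Eremenko and M.~Yu. Lyubich, Dynamical properties of some classes of entire functions, \emph{Ann. Inst. Fourier} 42 (1992), 989--1020.

\bibitem{Fa} P. Fatou, Sur l'it\'eration analytique et les substitutions permutables, \emph{J. Math. Pures Appl.} (9) 2 (1923), 343--384.

\bibitem{Ga} D. Gaier, \emph{Lectures on complex approximation}, Birkh\"auser, 1987.

\bibitem{Ju} G. Julia, M\'emoire sur la permutabilit\'e des fractions rationnelles, \emph{Ann. Sci. \'Ecole Norm. Sup.} (3) 39 (1922), 131--215.

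\bibitem{Ku} D. Kumar, A survey on permutable transcendental entire functions and their dynamics, arXiv:2607.25882.

\bibitem{Le} G. Levin, Symmetries on the Julia set, \emph{Math. Notes} 48 (1990), 1126--1131.

\bibitem{LP} G. Levin and F. Przytycki, When do two rational functions have the same Julia set?, \emph{Proc. Amer. Math. Soc.} 125 (1997), 2179--2190.

\bibitem{Ma} B. Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem{Ne} R. Nevanlinna, \emph{Analytic functions}, Springer, 1970.

\end{thebibliography}

\end{document}
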